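\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newcommand{\Sthree}{\mathbb{S}^3}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\wt}{\widetilde}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\begin{document}

\begin{abstract}
We construct hyperbolic $3$-orbifolds, each of which is covered by infinitely many knot complements in $\Sthree$. The orbifolds are pairwise incommensurable, have bounded volume and rigid cusps, and contain totally geodesic turnovers. The knot complements therefore have hidden symmetries and contain closed, embedded, totally geodesic surfaces, whose genus can be prescribed. This disproves conjectures of Reid--Walsh and of Chesebro--DeBlois--Mondal.
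\end{abstract}

\title{Infinitely many commensurable knot complements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

So far, seven hyperbolic knot complements in $\Sthree$ have been found to cover an orbifold with a \emph{rigid cusp}, one whose cross-section is a Euclidean turnover. They are the complements of the figure-eight knot, of the two dodecahedral knots of Aitchison--Rubinstein \cite{AR}, and of four knots that DeBlois--Gharagozlou--Hoffman \cite{DGH} discovered by a computer search among covers of prism orbifolds. The significance of those four comes from two features of an orientable prism orbifold: its cusp is rigid, and it contains a totally geodesic hyperbolic turnover. We show that knot complements cover orbifolds with both features in abundance.

\begin{theorem}\label{main}
There is an infinite family of pairwise incommensurable hyperbolic $3$-orbifolds of bounded volume, each of which has a rigid cusp, contains an embedded totally geodesic turnover, and is covered by infinitely many knot complements in $\Sthree$.
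\end{theorem}

Theorem \ref{tech} gives the covering degrees, and allows any closed orientable $3$-manifold in place of $\Sthree$. Our orbifolds are built for the purpose, and we do not claim that any further knot complements cover \emph{prism} orbifolds.

Sections \ref{hs} and \ref{tg} draw consequences, and Section \ref{methods} explains the method. Section \ref{background} collects known results. Section \ref{cusp} describes a neighborhood of the cusp and its covers. Section \ref{flex} shows that, up to attaching one two-handle, finitely many covers of an orbifold can be prescribed at will. We prove the main theorem in Section \ref{proof} and close with questions in Section \ref{questions}.

\subsection{Hidden symmetries and commensurability}\label{hs}
An isometry between finite covers of a hyperbolic manifold is a \emph{hidden symmetry} if it is not the lift of an isometry of the manifold. Neumann--Reid showed that a knot complement has one exactly when it covers a rigid-cusped orbifold \cite[Prop.~9.1]{NR}. They conjectured that the figure-eight and dodecahedral knots are the only examples, which \cite{DGH} disproved. Other work has excluded large families of knots; see for instance \cite{RW,CDHMMW} and, recently, \cite{Mondal}. Question 8.1 of \cite{DGH} asks whether there are infinitely many examples. Chesebro--DeBlois--Mondal conjectured that only finitely many lie below any given volume \cite[Conj.~0.1]{CDM}. Fixing the covering degree in Theorem \ref{tech} answers the question and disproves the conjecture.

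\begin{corollary}
There are infinitely many pairwise incommensurable hyperbolic knot complements in $\Sthree$ with hidden symmetries and uniformly bounded volume.
\end{corollary}

Reid--Walsh conjectured that a commensurability class contains at most three hyperbolic knot complements \cite[Conj.~5.2(i)]{RW}. Three is attained infinitely often \cite{Hoffman}, and Boileau--Boyer--Cebanu--Walsh proved the bound for knots without hidden symmetries \cite{BBCW}. Fixing the orbifold in Theorem \ref{tech} disproves the conjecture and answers Question 8.4 of \cite{DGH}.

\begin{corollary}
Infinitely many commensurability classes each contain infinitely many hyperbolic knot complements in $\Sthree$.
\end{corollary}

\subsection{Totally geodesic surfaces}\label{tg}
Menasco--Reid conjectured that closed, embedded, totally geodesic surfaces never occur in hyperbolic knot complements \cite{MR}. Leininger found such surfaces in two-component link complements, and nearly geodesic ones in knot complements \cite{Leininger}. To our knowledge the four knots of \cite{DGH} were the only counterexamples. Theorem \ref{tech} gives:

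\begin{corollary}
For all $g\ge2$ and $m\ge 1$, infinitely many hyperbolic knot complements in $\Sthree$ contain $m$ disjoint closed, embedded, totally geodesic surfaces of genus $g$.
\end{corollary}

\subsection{Methods}\label{methods}
No computer is used. Near a $(3,3,3)$-cusp we find a simple closed curve $c$, some of whose lifts are crossing circles of the knot. These bound disks once the cusp is filled. From copies of $c$ we build a link whose preimage cancels, after filling, in every sheet of the cover but one. In the remaining sheet it performs any surgery we like. This lets us realize a repeatable decomposition of $\Sthree$ by covers of one orbifold.

Several ideas are borrowed. The cancelling pairs of curves are the basic claspers of Goussarov and Habiro \cite{Habiro}. Commutators in $A_5$ serve as logical conjunctions, as in Barrington's theorem \cite{Barrington}. Lemma \ref{graph} is in the spirit of the realization of groups as quotients of knot groups \cite{GA,Johnson}. Section \ref{simple} combines Brunnian curves with a theorem of Myers, in the spirit of Kawauchi's imitations \cite{Kawauchi}. Repeated tangles were used to study commensurability in \cite{CD}, and rigid suborbifolds are the source of geodesic surfaces in \cite{MR,DGH}.

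\section{Background: surgery, hyperbolization and the knotted Y}\label{background}

Manifolds and orbifolds are oriented, and covers are orientation-preserving orbifold covers. Curves and arcs avoid singular sets. Monodromy acts on the right, and a tilde denotes a full preimage. For a curve $a\subset\partial Y$, we write $Y[a]$ for $Y$ with a two-handle attached along $a$.

A compact $3$-manifold is \emph{simple} if it is irreducible and boundary-irreducible, and if every incompressible torus, and every incompressible annulus with boundary in non-torus components, is boundary-parallel. We use the following results.

\begin{enumerate}
\item[(A)] Two compact connected $3$-manifolds with identified boundaries are related, rel boundary, by surgery on a framed link (Lickorish--Wallace; see \cite{Roberts}).
\item[(B)] In a compact connected $3$-manifold with connected boundary of genus at least two, every proper arc is homotopic rel endpoints to one whose exterior is hyperbolic with totally geodesic boundary \cite[Thm.~1.1]{Myers}, \cite{Thurston82}. All finite covers of this exterior are simple.
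\item[(C)] A simple manifold with nonempty boundary consisting of tori, if not Seifert fibered, has hyperbolic interior of finite volume \cite{Thurston82}. So does every orbifold that it finitely covers \cite{BLP}. Sufficiently long Dehn fillings on torus cusps of a hyperbolic orbifold are hyperbolic, and their volumes converge to the original volume strictly from below \cite{DM}.
\item[(D)] For $d\geq8$ we have $H_2(A_d;\ZZ)=\ZZ/2$, detected by the double cover in $\mathrm{Spin}(d)$ \cite{Schur}. Let $v=(13)(24)$ and $u=(12)(34)u'$, where $u'$ is an even permutation of the other letters. The lifts of $u$ and $v$ anticommute, so the torus with monodromy $(u,v)$ represents the nonzero class. In particular $H_2(A_{d-1})\to H_2(A_d)$ is onto.
\end{enumerate}

\begin{lemma}\label{Y}
There is a compact orbifold $O^+$, bounded by the turnover $T=S^2(2,3,12)$, with the following property. For each $g\ge2$ it has a simple manifold cover $Q_g$ of degree $24(g-1)$ that embeds in $\Sthree$ and has connected boundary of genus $g$.
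\end{lemma}

\begin{proof}
Let $Q_2$ be the exterior of Thurston's knotted Y, which is Kinoshita's $\theta$-curve. It is glued from two regular truncated hyperbolic tetrahedra with dihedral angles $\pi/6$, and has geodesic boundary \cite[\S3.3]{ThurstonBook}. Let $O^+$ be the quotient of its universal cover by the orientation-preserving symmetries of the tiling by these tetrahedra. Then $\partial O^+=T$, and $Q_2\to O^+$ has degree $24$. Each cycle of the $\theta$-curve is unknotted (see \cite{OT}), so the $(g-1)$-fold cyclic cover branched over one of them is $\Sthree$. Let $Q_g$ be the preimage of $Q_2$ in this cover.
\end{proof}

\section{A neighborhood of the cusp and its covers}\label{cusp}

Let $\zeta=e^{2\pi i/3}$. Let $\Delta$ be generated by $z\mapsto\zeta z$ and the translations by $\ZZ[\zeta]$, so that $\CC/\Delta=S^2(3,3,3)$. Let $J=\{|z|\le1\}\times[-1,1]$, with the action of the dihedral group $D_3$ generated by $(z,t)\mapsto(\zeta z,t)$ and $(z,t)\mapsto(\bar z,-t)$. Fix a small $\varepsilon>0$ and define
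\[ C=(\CC/\Delta\times[0,1])\cup J/D_3,\qquad\text{glued by }(z,1)\mapsto(\varepsilon z,0). \]
The boundary component $\CC/\Delta\times\{1\}$ will be the cusp. The other one is $\partial_+C=S^2(2,2,3,3)$.

The unit edges of the triangular lattice $\ZZ[\zeta]$ form a single $\Delta$-orbit. Together with the six segments $\{z^6=1\}\times[-1,1]$ of $J$, they project to an embedded arc $\alpha\subset\partial_+C$ joining the two cone points of order two. Let $P_1$ be a regular neighborhood of $\alpha$, let $c=\partial P_1$, and let $P_2$ be the other disk bounded by $c$. A component of $\wt\alpha$ in a manifold cover contains an even number $2j$ of lattice edges. It is the core of an annulus of $\wt P_1$, each boundary curve of which covers $c$ with degree $j$.

Now let $\mathcal T$ be a finite planar tree with $m/2$ edges. Walking once around $\mathcal T$ traverses each edge twice. Number the traversals by $\ZZ/m$ in order. In the torus $\mathbb T=\CC/\langle1,m\zeta\rangle$ let $p_i=i\zeta$. For each edge, with traversals $i$ and $j$, attach a copy of $J$ to $\mathbb T\times[0,1]$ by
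\[ (z,1)\mapsto(p_i+\varepsilon z,0),\qquad (z,-1)\mapsto(p_j+\varepsilon\bar z,0). \]
The result is a compression body $\wt C$ that covers $C$ with degree $3m$. Fill $\mathbb T\times\{1\}$ with a solid torus whose meridians are the horizontal circles. This gives a handlebody $W$, and we let $K\subset W$ be the core of the solid torus.

\begin{lemma}\label{W}
\begin{enumerate}
\item[(a)] For each edge $e$ of $\mathcal T$, a component of $\wt\alpha$ bounds a disk $D_e\subset W$. The two adjacent components of $\wt c$ have degree one.
\item[(b)] These disks cut $W$ into solid tori, one for each vertex of $\mathcal T$. If the vertex has valence $\ell$, the components of $\wt c$ on its solid torus have total degree $3\ell$. Those not adjacent to the disks come in pairs of equal degree, and this degree exceeds one if $\ell\ge3$.
\item[(c)] The annuli $\wt P_1$ are incompressible in $\wt C$, and every essential disk in $\wt C$ meets $\wt\alpha$ at least twice.
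\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_e$ be the union of the meridian disks bounded by the horizontal circles through $p_i$ and $p_j$ and the band $\{z\in\mathbb R\}$ of $J$. Its boundary is a component of $\wt\alpha$ containing two lattice edges. This proves (a).

The meridian disks cut the filled torus into $m$ pieces, one for each corner passed on the walk around $\mathcal T$. The half $\{\operatorname{Im}z>0\}$ of $J$ joins the piece after $p_i$ to the piece before $p_j$. These are consecutive corners at one vertex. So the $\ell$ pieces at a vertex form a solid torus. Each piece carries two non-horizontal lattice edges, and a component of $\wt\alpha$ made of such edges runs through all $\ell$ pieces. Together with (a), this gives (b).

For (c), suppose an essential disk meets $\wt\alpha$ at most once, and choose it to meet the co-cores of the handles $J$ minimally. If it meets them, some outermost subdisk misses $\wt\alpha$. The boundary of this subdisk is null-homotopic in $\mathbb T$. Its arc on $\partial\wt C$ therefore lifts to an arc in one lattice triangle that returns to the corner where it began. This arc can be pushed away, contradicting minimality. If the disk misses the co-cores, its boundary lifts to a loop in $\CC$ enclosing a lattice point. It then crosses all three lattice lines through that point, again a contradiction. Finally, $c$ is essential in $\partial_+C$, so the components of $\wt\alpha$ are essential in $\partial\wt C$. By what we have just shown they bound no disks.
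\end{proof}

\section{Prescribing covers up to a two-handle}\label{flex}

This section proves the following result.

\begin{theorem}\label{R}
Let $\Sigma$ be a closed $2$-orbifold whose components are hyperbolic and of genus zero, and let $c\subset\Sigma$ be a simple closed curve. Let $Y_1,\dots,Y_p$ be compact connected $3$-manifolds with covers $\partial Y_j\to\Sigma$ of degree $d_j$. Suppose for each $j$ that
\begin{itemize}
\item $d_j$ is divisible by $12$ and by twice the order of each cone point, and
\item the preimage of $c$ in $\partial Y_j$ has a component $c_j$ of degree one, and also a component of greater degree.
\end{itemize}
Then there are a compact orbifold $X$ with $\partial X=\Sigma$, manifold covers $\wt X_j\to X$ extending $\partial Y_j\to\Sigma$, and a framed knot $\gamma\subset X$ with trivial monodromy, such that:
\begin{enumerate}
\item the exterior of $\wt\gamma$ in each $\wt X_j$ is simple;
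\item for every integer $n$, the result $\wt X_j(n)$ of $1/n$-surgery on all components of $\wt\gamma$ satisfies $\wt X_j(n)[c_j]\cong Y_j[c_j]$ rel boundary.
\end{enumerate}
\end{theorem}

Since $\gamma$ has trivial monodromy, $\wt X_j(n)$ covers the orbifold $X(n)$ obtained by $1/n$-surgery on $\gamma$.

Let $\Omega_j$ be the set of sheets of the $j$th cover, let $\Omega=\bigsqcup\Omega_j$, and let $\cA=\prod\Alt(\Omega_j)$. Write $\cA_\omega$ for the stabilizer of $\omega\in\Omega$. Both $\cA$ and $\cA_\omega$ are products of nonabelian simple groups. Each is therefore normally generated by any element that is nontrivial in every factor.

Call a permutation \emph{semiregular} if the group it generates acts freely on $\Omega$. Let $n$ be $2$, $3$ or a cone order. A semiregular permutation of order $n$ preserving each $\Omega_j$ has an even number of cycles on each. So all such permutations lie in $\cA$ and are conjugate there. In particular the monodromy of $\Sigma$ lies in $\cA$. The monodromy $\sigma$ of $c$ is nontrivial in every factor.

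\subsection{A first orbifold}

\begin{lemma}\label{graph}
Let $N$ be the handlebody thickening a finite connected graph, so that $\partial N$ consists of a planar surface for each vertex and an annulus for each edge. Suppose a principal $\cA$-cover of $\partial N$ is given, whose monodromy $u$ around some edge $e$ is a semiregular involution. After regluing the cover across the annulus of $e$, we can embed $N$ in $\Sthree$ so that the cover extends to a connected cover of the exterior.
\end{lemma}

\begin{proof}
The cover defines a bordism class in $H_2(\cA)=\prod H_2(\Alt(\Omega_j))$. Regluing by an element $v$ that commutes with $u$ adds the class of the torus $(u,v)$. By (D) we can make the class zero. The cover then extends over a compact connected $3$-manifold $V$ bounded by $\partial N$. Taking connected sums with copies of $S^1\times S^2$, we make its monodromy onto $\cA$.

By (A), surgery on a framed link in $V$ turns $N\cup V$ into $\Sthree$. Passing a component of this link through $e$ multiplies its monodromy by a conjugate of $u$, and any conjugate can be obtained. Since $u$ normally generates $\cA$, we may assume that every component has trivial monodromy. The cover then extends over the surgered manifold.
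\end{proof}

\begin{lemma}\label{base}
There are a compact orbifold $X$ with $\partial X=\Sigma$ and a surjection $\pi_1X\to\cA$ such that:
\begin{enumerate}
\item[(a)] the associated covers $\wt X_j$ are manifolds and extend $\partial Y_j\to\Sigma$;
\item[(b)] the singular set is a connected graph, with an edge of order two;
\item[(c)] $\pi_1X$ is normally generated by $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
We build two graphs, specifying an $\cA$-cover of the planar surface at each vertex. At a \emph{vertex of type} $(2,2,n)$ or $(2,3,3)$, the cover is given by a free action on $\Omega$ of the corresponding spherical group, preserving each $\Omega_j$. Such actions exist by the divisibility hypothesis.

The first graph has a vertex for each component of $\Sigma$ cut along $c$, with the given cover. It has half-edges there for the cone points and for the two copies of $c$. Join each cone point of order $n$ to a new vertex of type $(2,2,n)$.

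The products of a conjugate of $\sigma$ and a conjugate of $\sigma^{-1}$ generate $\cA$. So a semiregular element of order three is a product of some number $s$ of them. This relation defines a vertex $v_0$ with one half-edge of order three and $2s$ half-edges labeled $\sigma^{\pm1}$. Join two of the latter to the two copies of $c$, and pair off the others by loops. We call these \emph{$c$-edges}.

From $v_0$ run a path of edges of order three, passing through vertices of type $(2,3,3)$ and ending at a vertex of type $(2,2,3)$. Use just enough intermediate vertices that every remaining half-edge of order two can be joined to one of them.

The second graph has the mirror image $\bar v_0$ of $v_0$, with $s$ loops as its $c$-edges. From $\bar v_0$ runs a path of the same kind, with two intermediate vertices. Choose the loops so that all the $c$-edges form a single arc when $v_0$ is matched with $\bar v_0$. The monodromies at the two ends of every edge are inverse up to conjugacy, so the covers can be glued across the edges. Along the $c$-edges, choose gluings whose composite is the original gluing along $c$.

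Apply Lemma \ref{graph} to each graph, regluing only at an edge of order two. Remove balls around $v_0$ and $\bar v_0$ and glue the complements, obtaining a single graph in $\Sthree$. Now remove a neighborhood of the arc of $c$-edges and of the vertices coming from $\Sigma$. Give the remaining edges their orders. The result is an orbifold $X$ satisfying (a) and (b).

The underlying space of $X[c]$ is $\Sthree$ minus balls, so $\pi_1X[c]$ is generated by meridians of singular edges. The gluing sphere meets the singular set once, so one edge of the path of order three has trivial meridian. Killing an element of order three kills the tetrahedral group. Hence all edges of the path, and all edges of order two attached to it, have trivial meridians. The groups of type $(2,2,n)$ are generated by these, so $\pi_1X[c]=1$.
\end{proof}

\subsection{Clean curves}\label{clean}
Let $X$ satisfy (a) and (b) of Lemma \ref{base}. Put $Z=\bigsqcup\wt X_j[c_j]$, and let $h\subset Z$ be the union of the two-handles. Let $R_0$ be a regular neighborhood of the union of $\partial X$ and the singular set. We will enlarge $R_0$ by one-handles. At each stage we write $R$ for the result and $U$ for the closure of its complement. Then $U$ is a connected manifold and $\pi_1U\to\cA$ is onto.

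We consider disjoint oriented curves on $\partial U$, framed by $\partial U$ and joined by paths to a base point in $U$. Among them are parallel copies of $c$, pushed through the collar of $\partial X$. Write $a_\omega$ for the lift of a curve $a$ that begins in the sheet $\omega$. We call $a$ \emph{clean at $\omega$} if $a_\omega$ is closed and null-homotopic in $\wt R\cup h$. By Dehn's lemma, such lifts bound disjoint disks in $\wt R\cup h$, and these disks induce their framings.

A \emph{move} on two curves $a,a'$ adds a one-handle to $R$, with feet at their base points, along an arc that follows their two base paths. It then replaces $a\cup a'$ by one of two curves, based on the new handle. The first is their band sum, which represents $aa'$. The second represents $[a,a']$. It is obtained by doubling $a$ and $a'$ and reconnecting the eight ends by four strands along the handle.

Let $\pi\in\cA$ and $S\subset\Omega$. Call $(\pi,S)$ \emph{attainable} if moves on parallel copies of $c$ can produce a curve with monodromy $\pi$ that is clean at every sheet outside $S$. Only the monodromies of the arcs matter, so any finite list of attainable pairs is realized by disjoint curves.

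\begin{lemma}\label{attain}
Let $\Phi$ be empty or a five-element subset of some $\Omega_j$. Then $(\pi,\Phi)$ is attainable for every $\pi\in\Alt(\Phi)$.
\end{lemma}

\begin{proof}
Fix $\omega\in\Omega$. The $\pi$ for which $(\pi,\Omega\setminus\{\omega\})$ is attainable form a normal subgroup of $\cA_\omega$, since we can take band sums, reverse orientations and change base paths. This subgroup contains a conjugate of $\sigma$, so it is all of $\cA_\omega$.

Now suppose that $S,S'\supset\Phi$, and that $(\pi,S)$ and $(\pi,S')$ are attainable for all $\pi\in\Alt(\Phi)$. Take one curve of each kind. At a sheet outside $S\cap S'$ both lifts are closed and one is null-homotopic, so the commutator is clean there. As $\Alt(\Phi)$ is perfect, $(\pi,S\cap S')$ is attainable for all $\pi\in\Alt(\Phi)$. The lemma follows by intersecting the sets $\Omega\setminus\{\omega\}$ for $\omega\notin\Phi$.
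\end{proof}

\subsection{Surgery in a single sheet}
In this subsection $X$ also satisfies (c) of Lemma \ref{base}. We keep track of framings using the oriented frame bundle $\Fr$, in which a framed arc defines a path. Let $\Gamma=\pi_1\Fr X$, and let $\cN$ be the kernel of $\Gamma\to\cA$.

\begin{lemma}\label{two}
For distinct $\omega,\omega'\in\Omega_j$, lifting loops defines a surjection
\[ \cN\to\pi_1(\Fr Z,\omega)\times\pi_1(\Fr Z,\omega'). \]
\end{lemma}

\begin{proof}
For $\nu\in\Omega_j$, the stabilizer of $\nu$ in $\Gamma$ maps onto $\pi_1(\Fr Z,\nu)$. Let $K_\nu$ be the kernel. The groups $K_\nu$ are permuted by conjugation, and each contains an element lying over a conjugate of $c$. Hence $K_\nu$ maps onto $\cA_\nu$.

The $K_\nu$ generate $\Gamma$. Indeed, $\Gamma$ is a central extension of $\pi_1X$ by a group $\langle z\rangle$ of order at most two. By (c), the quotient of $\Gamma$ by all the $K_\nu$ is generated by $z$. But $z$ is the square of a lift of a rotation of order two, so this quotient is trivial.

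Put $\cN_\nu=\cN\cap K_\nu$. Then $\cN/\cN_\nu\cong\pi_1(\Fr Z,\nu)$ and $[\cN,K_\nu]\subset\cN_\nu$. We must show that $\cN'=\cN_\omega\cN_{\omega'}$ equals $\cN$. For $\nu\ne\omega$, choose $k\in K_\omega$ taking $\omega'$ to $\nu$. Then $\cN_\nu=k^{-1}\cN_{\omega'}k\subset\cN'$. So $\cN'$ contains every $\cN_\nu$ and is normal in $\Gamma$. Moreover $\cN/\cN'$ is centralized by every $K_\nu$, and so is central in $\Gamma/\cN'$.

The image of $K_\nu$ in $\Gamma/\cN'$ is isomorphic to $\cA_\nu$. Thus $\Gamma/\cN'$ is a perfect central extension of $\cA$ that splits over $\cA_\omega$. Its kernel is therefore a quotient of the cokernel of $H_2(\cA_\omega)\to H_2(\cA)$, which vanishes by (D).
\end{proof}

Suppose that some moves have been made and that one copy of $c$ remains unused. Let $Z^\circ\subset Z$ be the union of $\wt U$ with thin copies of the handles $h$, extended through the collar and attached along lifts of this spare curve. Then $Z\setminus Z^\circ$ is a regular neighborhood of $\partial Z\cup G$. Here $G$ is the graph formed by the preimages of the singular set and of the cores of the one-handles.

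\begin{lemma}\label{tangle}
Let $\mathbf t$ be a framed tangle of arcs in $U$, with ends off the spare curve. Select a \emph{primary} lift of each arc, and for some arcs also a \emph{secondary} lift in the same $\wt X_j$. Let $\mathbf s$ be any framed tangle in $Z^\circ$ whose arcs have the same ends as the selected lifts.

Then we can re-embed $\mathbf t$, keeping its ends and monodromy, so that the selected lifts are isotopic in $Z^\circ$ to a tangle obtained from $\mathbf s$ by passing primary arcs through $G$.
\end{lemma}

\begin{proof}
By Lemma \ref{two} we can make each selected lift homotopic in $\Fr Z$ to its counterpart in $\mathbf s$. The kernel of $\pi_1\Fr Z^\circ\to\pi_1\Fr Z$ is normally generated by suitably framed meridians of $G$. These are lifts of loops that are trivial in $\Gamma$. Inserting such loops into $\mathbf t$ changes neither the monodromy nor any class in $\Fr Z$. It lets us make each secondary lift homotopic to its counterpart in $\Fr Z^\circ$. Passing the primary arcs of $\mathbf s$ through $G$ does the same for those arcs.

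The two tangles in $Z^\circ$ are now related by isotopy and crossing changes, since an even change of framing is also effected by crossing changes. It remains to realize one crossing change.

A crossing change is a clasping finger move along a framed arc $\kappa$ between selected lifts. By general position, we may assume that $\kappa$ lies in $\wt U$ and projects to an embedded arc $\bar\kappa$ that meets $\mathbf t$ only at its ends. Perform the finger move along $\bar\kappa$. This preserves the monodromy, and upstairs it performs finger moves along all lifts of $\bar\kappa$. A lift with an end on an unselected arc does not affect the isotopy class of the selected tangle. Besides $\kappa$, at most one lift of $\bar\kappa$ begins on a selected arc. We need this lift to end on an unselected arc.

To arrange this, band-sum $\bar\kappa$ with curves just inside $U$ that are parallel to the spare copy of $c$. Choose the bands so that the lifts attached to $\kappa$ are the ones that bound disks through the two-handle of $Z^\circ$. This does not change $\kappa$ up to isotopy in the complement of the selected tangle. It multiplies the monodromy of $\bar\kappa$ by an arbitrary element of the stabilizer of the sheet of $\kappa$. That stabilizer is transitive on the other sheets of $\Omega_j$.
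\end{proof}

\begin{prop}\label{any}
For every framed link $L\subset Z$ there is a framed link $L'\subset X$, whose components have trivial monodromy, such that surgeries on $L$ and on $\wt{L'}$ give the same manifold rel boundary.
\end{prop}

\begin{proof}
Adding split unknots with framing $1$, we can divide the components of $L$ into pairs, each lying in one $\wt X_j[c_j]$. We make the following construction for all pairs simultaneously.

Choose five-element sets $\Phi^1,\Phi^2\subset\Omega_j$ that meet in a single sheet $\omega$. By Lemma \ref{attain}, for $i=1,2$ there is a curve $a^i$ that is clean outside $\Phi^i$ and whose monodromy is a $3$-cycle taking $\omega$ to another sheet $\omega^i$. At its base point, plumb a band $t^i\subset U$ with trivial monodromy to an annular neighborhood of $a^i$. The result is a once-punctured torus. Its boundary $\lambda^i=[a^i,t^i]$ has trivial monodromy, and we frame it by the torus. Clasp $\lambda^1$ with $\lambda^2$ along a framed arc $\eta$ that follows the two base paths. The clasped curves are the two components of $L'$ belonging to our pair.

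Consider a sheet $\nu\ne\omega$. Then $\nu\notin\Phi^i$ for some $i$. Compressing the lifted torus along the disk bounded by $a^i_\nu$ gives a disk bounded by $\lambda^i_\nu$. After clasping, $\lambda^i_\nu$ is therefore a $0$-framed meridian of its partner. These disks are disjoint, and each meets no other component of $\wt{L'}$. So all these pairs cancel, and only the pair in the sheet $\omega$ remains.

The curve $\lambda^i_\omega$ is the band sum, along the arc $a^i_\omega$, of the loops $t^i_\omega$ and $t^i_{\omega^i}$. Suppose that $t^i_{\omega^i}$ is a short untwisted arch over the lift of $a^i$. Then this band retracts, and the remaining pair is isotopic to the loops $t^1_\omega$ and $t^2_\omega$ clasped along $\eta_\omega$.

Any two-component framed link is obtained by clasping two framed loops along an arc. So after an isotopy, the given pair of components of $L$ specifies arcs in $Z^\circ$ as targets for $t^1_\omega$, $t^2_\omega$ and $\eta_\omega$. Take these three lifts as primary. Take the $t^i_{\omega^i}$ as secondary, with short arches as targets, and apply Lemma \ref{tangle}. Passing primary arcs through $G$ does not change the isotopy class in $Z$ of the link that they define. Hence the uncancelled part of $\wt{L'}$ is isotopic to $L$.
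\end{proof}

Use (A) to choose $L$, and perform surgery on $L'$. The new orbifold $X$ still satisfies (a) and (b) of Lemma \ref{base}, and now $\wt X_j[c_j]\cong Y_j[c_j]$ rel boundary.

\subsection{A knot with simple exterior}\label{simple}
We complete the proof of Theorem \ref{R} by constructing $\gamma$ in this new $X$, starting again from $R_0$. Let $F_0$ be the frontier of $R_0$.

\smallskip\noindent\emph{Step 1: a pants decomposition.}
The lifts of $c$ have different degrees, so $c$ has at least two cone points on each side in $\Sigma$. It therefore has infinite order in $\pi_1R_0$. Since the singular set is connected, $c$ does not separate $F_0$, and $F_0$ has genus at least two.

Extend $c$ to a pants decomposition of $F_0$ whose other curves do not separate $F_0\setminus c$. Let $\Lambda\subset H_1(F_0;\mathbb Q)$ be the half-dimensional subspace that dies in the underlying space of $R_0$. Choose a simple closed curve in $F_0\setminus c$ that is not in $\Lambda$ and has nonzero algebraic intersection with each of the other pants curves. This is possible because the conditions exclude only finitely many proper subspaces of $c^\perp$. After a high power of the Dehn twist along this curve, none of the other pants curves lies in $\Lambda$.

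Now every pants curve has infinite order in $\pi_1R_0$. By the equivariant loop theorem \cite{MY}, each pair of pants is $\pi_1$-injective in $R_0$.

\smallskip\noindent\emph{Step 2: the knot.}
Let $b_1,\dots,b_s$ consist of two parallel copies of each pants curve. By Lemma \ref{attain}, further copies of $c$ yield curves $a_1,\dots,a_s$ that are clean at every sheet. Use moves to form
\[ \gamma=[a_1,b_1]\cdots[a_s,b_s]\subset\partial U. \]
This curve is clean at every sheet, whichever arcs are used in these last moves. So $\gamma$ has trivial monodromy, and $\wt\gamma$ bounds disjoint disks in $Z$ that induce its framing. This proves conclusion (2).

By (B), we can choose the arc of the final move so that $\wt U$ is simple and has no torus boundary. Let $F$ be the complement in $\partial\wt U$ of an open neighborhood of $\wt\gamma$.

\smallskip\noindent\emph{Step 3: $F$ is incompressible in $\wt R$.}
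We show that at every stage, each essential disk in $\wt R$ meets the preimage of the current multicurve at least twice. Initially this follows from Step 1, since each pants curve occurs at least twice. The curves remain homotopically nontrivial at every stage, by normal forms in free products.

Suppose the claim holds before some move and fails after it. Choose an offending disk that meets the co-cores of the new handles minimally. If it meets them, some outermost subdisk misses the new multicurve. Regard this subdisk as a disk in the old $\wt R$. Its boundary crosses one foot in a chord, so it meets the old multicurve at most once. The boundary therefore bounds a disk in $\partial\wt R$. By parity and the nontriviality of the curves, that disk misses the old multicurve, and hence misses all the other feet. Pushing across it removes intersections with the co-cores and creates none with the new multicurve. This contradicts minimality. If the offending disk misses the co-cores, the same reasoning shows that it is inessential.

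\smallskip\noindent\emph{Step 4: only powers of $\gamma$ conjugate $\gamma$ to $\gamma^{\pm1}$ in $\pi_1R$.}
The added handles form a ball with one foot on each initial curve. The curve $\gamma$ is a word $w$ in the initial curves, in which cyclically adjacent letters name different curves. The group $\pi_1R$ acts on the Bass--Serre tree dual to the feet, with trivial edge stabilizers. Since the initial curves have infinite order, $\gamma$ translates along an axis, and this axis spells out the powers of $w$.

An element conjugating $\gamma$ to $\gamma^{\pm1}$ preserves the axis, and so identifies $w$ with a cyclic permutation of $w^{\pm1}$. No nontrivial element of a free group is conjugate to its inverse. Also $w$ is not a proper power, being a product of at least two words in disjoint sets of letters. The element therefore acts on the axis as a power of $\gamma$ does, and equals that power.

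\smallskip\noindent\emph{Step 5: the exterior is simple.}
The exterior of $\wt\gamma$ is $\wt R\cup_F\wt U$. Both pieces are irreducible and $F$ is incompressible in both. Moreover $\wt R$ is a compression body with negative boundary $\bigsqcup\partial\wt X_j$. So the exterior is irreducible and boundary-irreducible.

Let $A$ be an incompressible torus, or an incompressible annulus with boundary in $\partial\wt X_j$, that meets $F$ minimally. If $A$ misses $F$, it lies in the compression body and is boundary-parallel. Otherwise each component of $A\cap\wt U$ is an annulus parallel into $\partial\wt U$. By minimality, it is parallel to an annulus containing a component of $\wt\gamma$. So every curve of $A\cap F$ is parallel to a component of $\wt\gamma$.

No annulus in $\wt R$ joins such a curve to $\partial\wt X_j$, because $\gamma$ fixes no vertex of the tree. Thus $A$ is a torus. By Step 4, each annulus of $A\cap\wt R$ is homotopic rel boundary into a neighborhood of one component of $\wt\gamma$. Hence $A$ is homotopic into a boundary torus, and so is parallel to it. This proves conclusion (1), and with it Theorem \ref{R}.\qed

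\section{Proof of the main theorem}\label{proof}

Theorem \ref{main} follows from the case $\mathcal M=\Sthree$ of the next result.

\begin{theorem}\label{tech}
Let $\mathcal M$ be a closed connected orientable $3$-manifold and let $g\ge2$. There is an infinite sequence of pairwise incommensurable hyperbolic $3$-orbifolds $O_n$ of bounded volume. Each has a single cusp, of type $(3,3,3)$, and contains an embedded totally geodesic turnover. For every $k\ge3$, each $O_n$ is covered with degree $144(g-1)(2k+1)$ by the complement $M_{n,k}$ of a knot in $\mathcal M$.

Each $M_{n,k}$ has hidden symmetries and contains $6(2k+1)$ disjoint closed, embedded, totally geodesic surfaces of genus $g$.
\end{theorem}

\subsection{A repeatable decomposition}
Put $q=24(g-1)$. Let $\mathcal T_k$ be the following planar tree. A central vertex, forming \emph{layer} $0$, has $q$ legs. Each leg passes through one vertex in each of the layers $1,\dots,k$. Each vertex of a leg in layers $1,\dots,k-1$ carries one leaf, always on the same side, and each in layer $k$ carries two. A leaf belongs to the layer of its neighbor.

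Form $\wt C$ and $W$ from $\mathcal T_k$ as in Section \ref{cusp}. By Lemma \ref{W}(b), the components of $\wt c$ have total degree $3q$ in layer $0$, $12q$ in each middle layer, and $15q$ in layer $k$. So $\wt C\to C$ has degree $6q(2k+1)$.

Divide $\Sthree$ into layers $0,\dots,k$ by parallel spheres $S_1,\dots,S_k$. Embed $W$ layer by layer, so that $S_i\cap W$ consists of the $q$ disks $D_e$ between layers $i-1$ and $i$. The middle layers of $W$ are copies of one another, compatibly with the covering map and with the gluings between layers. We can therefore use the same embedding in every middle layer. Here and below we make the same choices for all $k$.

For $1\le i\le k$ define a region $Y^1_i$ in the exterior of $W$ as follows. Start with the part outside $W$ of a thin neighborhood of $S_i$. It meets $W$ in the annuli of $\wt P_1$ around the $q$ disks. Next take thin exterior collars of the annuli of $\wt P_1$ that lie in the interior of layer $i$, and also of layer $0$ if $i=1$. Join each collar to the thickened sphere by a tube within its layer.

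The frontier of $Y^1_i$ in the exterior of $W$ consists of two connected planar surfaces. The one facing layer $i-1$ has boundary of total degree $q$ over $c$, or $3q$ if $i=1$. The one facing layer $i$ has boundary of total degree $11q$, or $15q$ if $i=k$.

In each of these four cases the degree is divisible by $24$, and the monodromy of $c$ is even by Lemma \ref{W}(b). In such a degree the fixed-point-free involutions generate the alternating group. So the monodromy is a product of such involutions that generate a transitive group. Their number can be increased by two, by repeating one, or by three, using a free action of $(\ZZ/2)^2$. We may therefore use the same number $r\ge3$ in all four cases.

Let $E$ be a disk with $r$ cone points of order two, with $\partial E=c$. The involutions define connected covers of $E$ with the required boundaries. Add small trivial one-handles to the $Y^1_i$ until their frontier components have the genera of these covers. The union $\wt E$ of the frontiers then covers $E$, extending $\wt c\to c$.

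For $0\le i\le k$, let $Y^2_i$ be the closure of the part of layer $i$ outside $W$ and the regions $Y^1_j$. It is connected, and its boundary covers $P_2\cup E$ with degree $3q$, $12q$ or $15q$. Remove from $Y^2_i$ respectively $3$, $12$ or $15$ copies of the manifold $Q_g$ of Lemma \ref{Y}, embedded in disjoint balls. Finally, replace $Y^2_0$ by its connected sum with $\mathcal M$. We have obtained a decomposition
\begin{equation}\label{decomp}
\mathcal M=W\cup\bigcup_{i=1}^kY^1_i\cup\bigcup_{i=0}^kY^2_i\cup\bigl(6(2k+1)\text{ copies of }Q_g\bigr).
\end{equation}
Here $\partial Y^1_i$ covers $\Sigma_1=P_1\cup E$, with degree $14q$, $12q$ or $16q$, and $\partial Y^2_i$ covers $\Sigma_2=(P_2\cup E)\sqcup T$. As manifolds equipped with these boundary covers, the $Y^1_i$ fall into three types: first, middle and last. So do the $Y^2_i$. These six types do not depend on $k$.

\subsection{The orbifolds and their covers}
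Each of the six types satisfies the hypotheses of Theorem \ref{R}. Its degree is a multiple of $24$, and the cone orders are among $2$, $3$ and $12$. By Lemma \ref{W}, its boundary contains a lift of $c$ of degree one that bounds a disk in $W$, which we take as $c_j$. It also contains a lift of greater degree.

Apply Theorem \ref{R} to the three types over $\Sigma_1$, and again to the three types over $\Sigma_2$. This gives pairs $(X_1,\gamma_1)$ and $(X_2,\gamma_2)$. Gluing along $P_1$, $P_2$, $E$ and $T$, define
\[ O_n=C\cup X_1(n)\cup X_2(n)\cup O^+. \]
Its boundary is $S^2(3,3,3)$.

In \eqref{decomp}, replace $W$ by $\wt C$, and replace each region $Y$ by the cover of $X_1(n)$ or $X_2(n)$ that Theorem \ref{R} supplies for its type. The covering maps agree along the gluing surfaces. So the resulting manifold $M_{n,k}$ covers $O_n$, with degree $6q(2k+1)=144(g-1)(2k+1)$.

Fill the boundary torus of $M_{n,k}$ so that $\wt C$ becomes $W$ again. The chosen curves $c_j$, one for each region, can be pushed slightly into $\wt P_1$ or $\wt P_2$. They then bound disjoint disks in $W$, parallel to disks $D_e$. Transfer a neighborhood of each disk from $W$ to its region. By Theorem \ref{R}(2), each enlarged region is homeomorphic rel boundary to the corresponding enlarged region of \eqref{decomp}. Hence the filled manifold is $\mathcal M$, and $M_{n,k}$ is the exterior of the knot $K\subset\mathcal M$.

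\subsection{Hyperbolicity}
Let $O^\circ$ be the exterior of $\gamma_1\cup\gamma_2$ in $O_0$, and let $M^\circ$ be its preimage in $M_{0,3}$. Then $M^\circ$ is the union of $\wt C$, the copies of $Q_g$, and the preimages $\wt X_1^\circ$ and $\wt X_2^\circ$ of the two knot exteriors. All of these pieces except $\wt C$ are simple.

First consider $B=\wt C\cup\wt X_1^\circ$. The annuli $\wt P_1$ are incompressible on both sides, so $B$ is irreducible. Suppose that a compressing disk for $\wt P_2\cup\wt E$ in $B$ meets $\wt P_1$ minimally. Then either it lies in one piece, or it has an outermost subdisk that crosses $\wt\alpha$ exactly once. Lemma \ref{W}(c) and the boundary-irreducibility of $\wt X_1^\circ$ exclude both possibilities.

An incompressible torus in $B$ that crosses $\wt P_1$ can be made to meet $\wt X_1^\circ$ in incompressible annuli, each of which is parallel into $\partial\wt X_1^\circ$. Every component of $\wt E$ has negative Euler characteristic, so these annuli are parallel into $\wt P_1$ and can be removed. The torus then lies in one piece and is boundary-parallel.

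Now $M^\circ$ is obtained by gluing simple manifolds to $B$, and to each other, along closed incompressible surfaces of genus at least two. So it is irreducible. Any incompressible torus can be isotoped off these surfaces, since it meets the simple pieces in boundary-parallel annuli. It is therefore boundary-parallel. As $M^\circ$ has boundary and contains a closed incompressible surface of genus at least two, it is not Seifert fibered.

By (C), $O^\circ$ is hyperbolic, and so is $O_n$ for all large $n$. The volumes of the $O_n$ are bounded and take infinitely many values. By theorems of Margulis and Borel, a commensurability class contains only finitely many orbifolds of bounded volume (see \cite[Chs.~10--11]{MacR}). After passing to a subsequence, the $O_n$ are therefore pairwise incommensurable.

The turnover $T$ contains no essential simple closed curves. So it is incompressible in $O_n$, and both of its sides are acylindrical. Neither side is an interval bundle. Each side therefore has a hyperbolic structure with geodesic boundary \cite{Thurston82,BLP}. The hyperbolic structure on a turnover is unique, so the two structures glue together. By Mostow--Prasad rigidity, $T$ is totally geodesic in $O_n$. Its preimage in $M_{n,k}$ consists of the boundaries of the $6(2k+1)$ copies of $Q_g$.

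Finally, the cover $M_{n,k}\to O_n$ is not normal, because $c$ has lifts of different degrees. An element of $\pi_1O_n$ that does not normalize $\pi_1M_{n,k}$ defines a hidden symmetry. This completes the proof of Theorem \ref{tech}. For fixed $n$ the $M_{n,k}$ have distinct volumes, and Theorem \ref{main} follows.\qed

\section{Further questions}\label{questions}

Our proof gives no useful estimate for the volume of $O_n$, and no diagrams of the knots. The orbifolds in \cite{DGH} are by contrast very small, and the following remains open.

\begin{question}
Do infinitely many knot complements in $\Sthree$ cover prism orbifolds? Can infinitely many cover a single one?
\end{question}

Our totally geodesic surfaces, like those of \cite{DGH}, come from a rigid-cusped quotient. We therefore leave open the following form of a question of Walsh recorded in \cite[\S8]{DGH}.

\begin{question}
Can a hyperbolic knot complement in $\Sthree$ without hidden symmetries contain a closed, embedded, totally geodesic surface?
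\end{question}

\end{document}
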